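\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\uV}{\underline{V}}

\begin{document}

\title{Optimal transport and regularity for the $\sigma_k$-Loewner--Nirenberg problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study for which domains the $\sigma_k$-Loewner--Nirenberg problem has a smooth solution. For $k=n$ we show that this is decided by an optimal transport problem between the domain and its complement. Every bounded smooth domain has a canonical, M\"obius invariant, volume preserving reflection onto its complement, and a $C^1$ solution must be the potential of this reflection. It follows that one side of a closed connected hypersurface carries a smooth solution if and only if the other side does. It also follows that two domains joined by a sufficiently thin neck carry no $C^1$ solution, even when the result is diffeomorphic to a ball. For every $k$, and for general concave operators, we prove that the solution is smooth on every union of balls through a common interior point. By duality, this contains the recent regularity theorem for smooth convex domains.
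\end{abstract}

\tableofcontents

\section{Introduction}

Let $n\geq 3$, let $\mathring g$ be the Euclidean metric, and identify $\Sn$ with $\R^n\cup\{\infty\}$. We write a conformal metric as $g=u^{\frac4{n-2}}\mathring g=v^{-2}\mathring g$. Its Schouten tensor, viewed as an endomorphism, is
\[
A^u=v\nabla^2v-\frac12|\nabla v|^2I .
\]
Write $\lambda(M)$ for the eigenvalues of a symmetric matrix $M$, $\sigma_k$ for the $k$-th elementary symmetric function, and $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. On a bounded domain $\Omega\subset\R^n$, with $d=\mathrm{dist}(\cdot,\partial\Omega)$, the $\sigma_k$-Loewner--Nirenberg problem reads
\begin{equation}\label{eq:LNa}
\sigma_k(\lambda(-A^u))=2^{-k}\tbinom nk,\quad \lambda(-A^u)\in\Gamma_k,\quad u>0\quad\text{in }\Omega,
\end{equation}
\begin{equation}\label{eq:LNb}
u(x)\to\infty\quad\text{as }d(x)\to0 .
\end{equation}
The problem is M\"obius invariant. It therefore makes sense on subsets of $\Sn$, and in particular on the complement
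\[
\hat\Omega:=\Sn\setminus\bar\Omega .
\]
Continuity and smoothness of a metric at $\infty$ are understood after an inversion.

For $k=1$ and smooth $\partial\Omega$, Loewner and Nirenberg \cite{LN} found a unique solution, and it is smooth. For $k\geq2$, Gonz\'alez, Li and Nguyen \cite{GLN} obtained a unique viscosity solution and proved that it is locally Lipschitz. Their proof uses the comparison principles of Li \cite{Li} and of Li, Nguyen and Wang \cite{LNW}.

For $k\geq 2$ this solution can be singular. On an annulus it is not $C^2$, by the classification of Chang, Han and Yang \cite{CHY}, and Li and Nguyen \cite{LiNg} showed that its gradient jumps across a sphere. Li, Nguyen and Xiong \cite{LNX} proved that the solution is smooth near $\partial\Omega$, and that it is not $C^1$ if $\partial\Omega$ is disconnected. For properties of the singular set, see J.~Wu \cite{Wu} and Duncan and Nguyen \cite{DN}.

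The papers \cite{LiNg,LNX} ask which domains have a smooth solution. Small perturbations of balls do, by Mazzeo and Pacard \cite{MP}. Very recently W.~Wu and Zhou \cite{WZ} proved that bounded convex domains do, which answers a question in \cite{LiNg}.

We show that for $k=n$ the question is really about the hypersurface $\partial\Omega$, whose two sides are coupled by a convex variational problem. Our first theorem constructs the solution of that problem. No boundary condition is imposed in it. By an open set with smooth boundary we mean the interior of a compact smooth $n$-dimensional submanifold with boundary, which need not be connected.

\begin{thm}\label{thm:OT}
Let $\Omega\subset\R^n$ be a bounded open set with smooth boundary. There is exactly one pair of continuous conformal metrics, $g=v^{-2}\mathring g$ on $\Omega$ and $\hat g=\hat v^{-2}\mathring g$ on $\hat\Omega$, with the following properties.
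\begin{enumerate}[(i)]
\item $4v(x)\hat v(y)\le|x-y|^2$ for all $x\in\Omega$ and $y\in\hat\Omega\setminus\{\infty\}$.
\item There is a Borel map $T:\Omega\to\hat\Omega$ which pushes $\vol_g$ forward to $\vol_{\hat g}$, such that equality holds in (i) at $(x,T(x))$ for almost every $x$.
\end{enumerate}
Both metrics are locally Lipschitz and solve \eqref{eq:LNa} with $k=n$ almost everywhere. Moreover $v/d\to1$ and $\hat v/d\to1$ at $\partial\Omega$. No compactly supported continuous change of the conformal factors which preserves (i) decreases the sum of the two volumes.
\end{thm}

We call $g$ and $\hat g$ the \emph{transport solutions}, and $T$ the \emph{reflection}. The proof shows that
\[
T(x)=x-\frac{2v(x)\nabla v(x)}{|\nabla v(x)|^2}\quad\text{almost everywhere.}
\]
By uniqueness, these objects commute with M\"obius transformations. For a ball they are the two Poincar\'e metrics and the inversion in the boundary sphere.

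\begin{rem}\label{rem:Lav}
We also prove that, for every $1\le k\le n$, the metrics given by the viscosity solutions on $\Omega$ and $\hat\Omega$ are no smaller than the transport solutions. They therefore satisfy (i). This is an analogue of Lavrentiev's inequality for the conformal radii of disjoint plane domains, and it is sharp for balls.
\end{rem}

The next theorem shows that the reflection decides the regularity of the viscosity solution.

\begin{thm}\label{thm:dual}
Let $\Omega\subset\R^n$ be a bounded domain with smooth boundary, let $k=n$, and let $u$ be the viscosity solution of \eqref{eq:LNa}--\eqref{eq:LNb}. If $u\in C^1(\Omega)$, then $u^{\frac4{n-2}}\mathring g$ is the transport solution, and $T$ is a continuous map of $\Omega$ onto $\hat\Omega$. Furthermore, the following are equivalent.
\begin{enumerate}[(a)]
\item The problem has a $C^2$ solution on $\Omega$.
\item $\hat\Omega$ is connected and the problem has a $C^2$ solution on $\hat\Omega$.
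\item $T$ agrees almost everywhere with a locally Lipschitz map $\Omega\to\hat\Omega$.
\end{enumerate}
In this case both solutions are smooth and $T$ is a diffeomorphism.
\end{thm}

For $k=n$, this explains the theorem of \cite{LNX}: a continuous map cannot send a connected set onto a disconnected one. The reflection also detects obstructions which are not topological.

\begin{thm}\label{thm:neck}
Let $k=n$. Let $D\subset\R^n$ be a bounded disconnected open set with smooth boundary, and let $N\subset\R^n$ be a compact set of measure zero. There is $\varepsilon>0$ with the following property. If a smooth domain $\Omega$ contains $D$ and lies in the $\varepsilon$-neighborhood of $D\cup N$, then \eqref{eq:LNa}--\eqref{eq:LNb} has no solution in $C^1(\Omega)$.
\end{thm}

For example, $D$ may consist of two balls with disjoint closures, $N$ may be a segment joining them, and $\Omega$ may be a dumbbell diffeomorphic to a ball.

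Theorem \ref{thm:dual} and \cite{WZ} suggest looking at complements of convex bodies. These turn out to have smooth solutions for every $k$. Borrowing a term from convex geometry \cite{MMR}, we call a bounded open set $\Omega$ a \emph{flower} with center $o\in\Omega$ if it is a union of open balls whose closures contain $o$. Equivalently, an inversion about $o$ maps $\Omega$ onto $\Sn\setminus K$, where $K$ is a compact convex set with non-empty interior.

\begin{thm}\label{thm:flower}
Let $\Omega$ be a flower and $1\le k\le n$. Then \eqref{eq:LNa}--\eqref{eq:LNb} has a unique viscosity solution, and this solution belongs to $C^\infty(\Omega)$. After an inversion about the center, the metric is $v^{-2}\mathring g$ with $\nabla^2v>0$ in $\R^n\setminus K$.
\end{thm}

\begin{rem}
No smoothness of $\partial\Omega$ is assumed here. Smooth examples are
\[
\Omega_\varepsilon=\big\{|x|^4<x_1^2+\varepsilon^2(x_2^2+\dots+x_n^2)\big\}\cup\{0\},
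\]
for which $K$ is a flat ellipsoid. These are dumbbells which decrease, as $\varepsilon\to0$, to two tangent balls. Thus two tangent balls can be joined by arbitrarily thin necks with smooth solutions. For $k=n$, Theorem \ref{thm:neck} says that this is impossible once the balls are at a positive distance.

For small $\varepsilon$, $\Omega_\varepsilon$ is not M\"obius equivalent to a convex domain. If it were, the supporting half-spaces would become closed balls in $K$, one through each point of $\partial K$, with a common point. But balls in $K$ through opposite points of its rim are disjoint.
\end{rem}

These results do not amount to a geometric characterization of the domains with smooth solutions. Criterion (c) is not a condition on the curvature of $\partial\Omega$, and the transport problem is tied to $k=n$.

Several ingredients have a history. For smooth metrics, $T$ is the composition of the two hyperbolic Gauss maps of an envelope of horospheres, as in Epstein's work on quasiconformal reflections \cite{Ep}. The local duality $\lambda\mapsto1/(4\lambda)$ for Schouten eigenvalues appears in Espinar, G\'alvez and Mira \cite{EGM}. The logarithmic cost is that of the reflector antenna problem, see Wang \cite{Wang}, and a nonlinear Kantorovich functional was used in hyperbolic geometry by Bertrand and Castillon \cite{BC}. In Theorem \ref{thm:OT} both measures are unknown and infinite, and the cost is singular where the two sets meet. The ideas behind Theorem \ref{thm:flower} are discussed in Subsection \ref{ssec:setup}.

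Finally, we state a version for general operators. Assume that
\begin{align}
&\Gamma\text{ is an open convex symmetric cone with }\Gamma_n\subset\Gamma\subset\Gamma_1,\label{eq:f1}\\
&f\in C^\infty(\Gamma)\cap C^0(\bar\Gamma)\text{ is symmetric, concave and homogeneous of degree one},\label{eq:f2}\\
&f>0\text{ and }f_{\lambda_i}>0\text{ in }\Gamma,\quad f=0\text{ on }\partial\Gamma,\quad f(\tfrac12,\dots,\tfrac12)=1,\label{eq:f3}
\end{align}
and replace \eqref{eq:LNa} by
\begin{equation}\label{eq:f}
f(\lambda(-A^u))=1,\quad\lambda(-A^u)\in\Gamma,\quad u>0 .
\end{equation}

\begin{thm}\label{thm:general}
Let $(f,\Gamma)$ satisfy \eqref{eq:f1}--\eqref{eq:f3}. Then Theorem \ref{thm:flower} holds for \eqref{eq:f} and \eqref{eq:LNb}. In addition, suppose that this problem has a smooth solution with $\lambda(-A^u)\in\Gamma_n$ on a bounded smooth domain $\Omega$. Then the problem for
\[
\hat f(\lambda):=f\Big(\frac1{4\lambda_1},\dots,\frac1{4\lambda_n}\Big)^{-1},\qquad\lambda\in\Gamma_n,
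\]
has a smooth solution on $\hat\Omega$.
\end{thm}

If $f$ is the normalized quotient $(\sigma_n/\sigma_{n-k})^{1/k}$ on $\Gamma_n$, then $\hat f$ is the normalized $\sigma_k^{1/k}$. The two statements together therefore give a smooth solution of \eqref{eq:LNa}--\eqref{eq:LNb} on every bounded smooth convex domain, as in \cite{WZ}.

Section \ref{sec:flower} contains the proof of Theorem \ref{thm:flower} and of the first statement of Theorem \ref{thm:general}. The other results are proved in Section \ref{sec:OT}.

\section{Regularity on flowers: Theorem \ref{thm:flower} and its generalization}\label{sec:flower}

Throughout this section $(f,\Gamma)$ satisfies \eqref{eq:f1}--\eqref{eq:f3}. This covers \eqref{eq:LNa}.

\subsection{The setup and main ideas of the proof}\label{ssec:setup}

Put $F(M)=f(\lambda(M))$ and
\[
W[v]=\frac12|\nabla v|^2I-v\nabla^2v,\qquad U=\{M:\lambda(M)\in\Gamma,\ F(M)\geq1\}.
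\]
The set $U$ is closed and convex. It is stable under the addition of non-negative matrices, and its elements have positive trace. Equation \eqref{eq:f} says that $W[v]\in\partial U$.

We use the terms sub- and supersolution as for $u$, so that they refer to the size of the metric. Thus a positive continuous $v$ is a \emph{subsolution} if $W[\varphi](x)\in U$ whenever $\varphi\in C^2$ touches $v$ from below at $x$. It is a \emph{supersolution} if $W[\varphi](x)\notin\mathrm{int}\,U$ whenever $\varphi$ touches $v$ from above at $x$. Both notions are preserved by M\"obius transformations and by locally uniform convergence to a positive limit. We need three results from \cite{GLN}.

\begin{enumerate}[(F1)]
\item On a bounded smooth domain, \eqref{eq:f} and \eqref{eq:LNb} have a unique continuous viscosity solution. It is locally Lipschitz, and $v/d\to1$ at the boundary.
\item If bounded smooth domains $\Omega_j\Subset\Omega_{j+1}$ exhaust a bounded domain $\Omega$, their solutions converge locally uniformly to a positive viscosity solution of \eqref{eq:f} in $\Omega$. See \cite[Section 4]{GLN}.
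\item Let $v_1$ be a subsolution and $v_2$ a supersolution in an open set $D\subsetneq\Sn$. If $\liminf v_1/v_2\geq1$ at $\partial D$, then $v_1\geq v_2$ in $D$.
\end{enumerate}
In (F3) the boundary is taken in $\Sn$, and $v_1/v_2$ does not depend on the stereographic chart. This form of the comparison principle follows from \cite[Proposition 2.2]{GLN}. Indeed, for $\theta>1$ the function $\theta v_1$ is a subsolution, and $\{\theta v_1<v_2\}\Subset D$.

The proof is carried out in the chart in which the center of the flower is at infinity.

\medskip
\noindent\underline{Step 1:} The convex envelope of a subsolution is a subsolution. Comparison then shows that $v$ is convex. Convex envelopes were introduced into viscosity theory by Alvarez, Lasry and Lions \cite{ALL}. Here the envelope is taken in the direction opposite to the one in \cite{WZ}. This is why the convexity of $U$ suffices and no inverse concavity of $f$ is needed.

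\medskip
\noindent\underline{Step 2:} Convexity gives $W[v]\le\frac12|\nabla v|^2I$, which is the second derivative bound missing from the general theory. Hence $v$ is smooth at finite points. A constant rank argument, of the type in Bian and Guan \cite{BG}, gives $\nabla^2v>0$.

\medskip
\noindent\underline{Step 3:} The bound in Step 2 degenerates at the center. We show that convexity survives a small rotation of $\Sn$, which moves the center to a finite point. The idea of such a perturbation is taken from the treatment of critical points in \cite{WZ}.

\subsection{Step 1: Convexity}

Let $V\in C^0(\R^n)$ be non-negative, with $V(x)/|x|^2\to c>0$ as $|x|\to\infty$, and let $\uV$ be the largest convex function below $V$. Then $\uV(x)/|x|^2\to c$ as well. Since $V$ grows superlinearly, every $x$ has a finite representation
\begin{equation}\label{eq:rep}
x=\sum t_ix_i,\qquad\uV(x)=\sum t_iV(x_i),\qquad t_i>0,\quad\sum t_i=1 .
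\end{equation}

\begin{lem}\label{lem:env}
Suppose that $\uV(x)>0$, and that $V$ is a subsolution near each point $x_i$ in \eqref{eq:rep} with $V(x_i)>0$. If $\varphi\in C^2$ touches $\uV$ from below at $x$, then $W[\varphi](x)\in U$.
\end{lem}

\begin{proof}
Write $V_i=V(x_i)$ and $p=\nabla\varphi(x)$. In this proof, sums run over the indices with $V_i>0$, and the other points are kept fixed. The function
\[
(y_i)\mapsto\sum t_iV(y_i)-\varphi\Big(x+\sum t_i(y_i-x_i)\Big)
\]
has a local minimum at $(x_i)$. Let $\varepsilon>0$. By the theorem on sums \cite[Theorem 3.2]{CIL}, there are symmetric matrices $X_i$ such that $(p,X_i)$ lies in the closed subjet of $V$ at $x_i$ and
\begin{equation}\label{eq:sums}
\sum t_iX_i(\xi_i,\xi_i)\geq\nabla^2\varphi(x)\Big(\sum t_i\xi_i,\sum t_i\xi_i\Big)-\varepsilon\sum|\xi_i|^2
\end{equation}
for all vectors $\xi_i$. As $U$ is closed, $\frac12|p|^2I-V_iX_i\in U$.

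Take $\xi_i=V_i\xi/\uV(x)$ in \eqref{eq:sums}, and put $\beta_i=t_iV_i/\uV(x)$. Then $\sum\beta_i=1$, and
\[
\sum\beta_iV_iX_i\geq\uV(x)\nabla^2\varphi(x)-C\varepsilon I
\]
with $C$ independent of $\varepsilon$. Therefore
\[
W[\varphi](x)+C\varepsilon I\geq\sum\beta_i\Big(\frac12|p|^2I-V_iX_i\Big)\in U .
\]
We conclude by letting $\varepsilon\to0$.
\end{proof}

\begin{prop}\label{prop:convex}
Let $K$ be a convex body with smooth boundary, and let $v^{-2}\mathring g$ be the solution on $\Sn\setminus K$. Then the extension $V$ of $v$ by zero to $K$ is convex on $\R^n$.
\end{prop}

\begin{proof}
Continuity of the metric at $\infty$ means that $v(x)/|x|^2\to c>0$. Let $H$ be an open half-space whose closure misses $K$. The function $\ell=\mathrm{dist}(\cdot,\partial H)$ is a solution in $H$, and $v/\ell\to\infty$ at $\partial H$ and at infinity. By (F3), $v\geq\ell$ in $H$. Taking the supremum over $H$ gives $V\geq\mathrm{dist}(\cdot,K)$.

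The distance to $K$ is convex, so $\uV\geq\mathrm{dist}(\cdot,K)$. By Lemma \ref{lem:env}, $\uV$ is a subsolution in $\R^n\setminus K$. The ratio $\uV/v$ tends to $1$ at infinity and, by (F1), at $\partial K$. Now (F3) gives $\uV\geq v$, so $\uV=V$.
\end{proof}

\subsection{Step 2: Smoothness and strict convexity at finite points}

\begin{lem}\label{lem:EK}
If $v>0$ is locally $C^{1,1}$ and $W[v]\in\partial U$ almost everywhere, then $v$ is smooth. In particular, a locally convex viscosity solution is smooth.
\end{lem}

\begin{proof}
On a small ball, $W[v]$ takes values almost everywhere in a compact set $\mathcal K\subset\partial U=\{F=1\}$. The operator $F_0(M)=\min_{A\in\mathcal K}\tr(DF(A)M)$ is concave and uniformly elliptic. By concavity and homogeneity, it agrees with $F$ on $\mathcal K$. Hence
\[
F_0\Big(-\nabla^2v+\frac{|\nabla v|^2}{2v}I\Big)=\frac1v
\]
almost everywhere, and so in the viscosity sense. The functions $|\nabla v|^2/v$ and $1/v$ are Lipschitz. Thus $v\in C^{2,\alpha}$ by \cite[Theorems 6.6 and 8.1]{CC}, and Schauder theory gives smoothness.

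A viscosity solution satisfies $\Delta v\le n|\nabla v|^2/(2v)$ in the viscosity sense. If it is locally convex, then it is locally Lipschitz, so locally $0\le\nabla^2v\le CI$. The equation holds at every point of twice differentiability, and the first statement applies.
\end{proof}

\begin{lem}\label{lem:rank}
Let $v$ be a smooth locally convex solution in a connected open set. If $\nabla^2v>0$ at one point, then $\nabla^2v>0$ everywhere.
\end{lem}

\begin{proof}
Let $\mu\geq0$ be the least eigenvalue of $\nabla^2v$, and write $(F^{ij})=DF(W[v])$ and $\mathcal F=\sum F^{ii}$. Suppose that $\varphi\in C^2$ touches $\mu$ from below at $x_0$. Let $e$ be a unit eigenvector for $\mu(x_0)$, and put
\[
s=\frac{v_e(x_0)}{v(x_0)},\qquad E(x)=e+s(x-x_0).
\]
The function $\nabla^2v(E,E)-\varphi|E|^2$ has a local minimum at $x_0$. At that point this gives $\nabla v_{ee}=\nabla\varphi$ and
\begin{equation}\label{eq:min}
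F^{ij}\varphi_{ij}\le F^{ij}\big(v_{eeij}+4sv_{eij}+2s^2v_{ij}\big)+C(\varphi+|\nabla\varphi|).
\end{equation}
Here and below $C$ is locally bounded in $x_0$. We differentiate $F(W[v])=1$ once and twice in the direction $e$, and use concavity. At $x_0$ we get
\[
F^{ij}(vv_{ij})_e=\mathcal F\mu v_e,\qquad F^{ij}(vv_{ij})_{ee}\le\mathcal F(\mu^2+\nabla v\cdot\nabla v_{ee}).
\]
By the choice of $s$,
\[
v\big(v_{eeij}+4sv_{eij}+2s^2v_{ij}\big)=(vv_{ij})_{ee}+2s(vv_{ij})_e-\mu v_{ij}\quad\text{at }x_0 .
\]
Substituting into \eqref{eq:min}, we find that $F^{ij}\mu_{ij}\le C(\mu+|\nabla\mu|)$ in the viscosity sense. By the strong maximum principle, either $\mu>0$ everywhere or $\mu\equiv0$.
\end{proof}

\subsection{Step 3: The center and the rest of the proof}

\begin{prop}\label{prop:pole}
Let $g=v^{-2}\mathring g$ be a viscosity solution in $\{|x|>R\}\cup\{\infty\}$, and suppose that $v$ is locally convex in $\{|x|>R\}$. Then $g$ is smooth, including at $\infty$, and $\nabla^2v>0$.
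\end{prop}

\begin{proof}
By Lemma \ref{lem:EK}, $v$ is smooth, and again $v(x)/|x|^2\to c>0$. Fix $M>\max_{|x|=2R}v$. Define $V=M$ for $|x|\le2R$ and $V=\max(v,M)$ elsewhere. This function is locally convex on $\R^n$, hence convex. Choose $\rho>2R+1$ such that $v>M+1$ for $|x|\geq\rho-1$. If $|\xi|$ is large, $V-\frac c2|x|^2-\xi\cdot x$ attains its minimum in $\{|x|>\rho\}$, and $\nabla^2v\geq cI$ at the minimum point. By Lemma \ref{lem:rank}, $\nabla^2v>0$ everywhere.

Let $\Phi_t$ be rotations of $\Sn$ which tend to the identity as $t\to0$, with $\Phi_t(\infty)\neq\infty$. Write $\Phi_t^*g=v_t^{-2}\mathring g$. On $\{|x|\geq2R\}$ we have $v_t/v\to1$ uniformly and $v_t\to v$ in $C^2_{\rm loc}$. Define $V_t$ from $v_t$ in the same way as $V$. For small $t$ it is continuous, and it equals $v_t$ for $|x|\geq\rho-1$.

For $|z|=\rho$, let $\ell_{t,z}$ be the affine function tangent to $V_t$ at $z$. We claim that, for small $t$,
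\begin{equation}\label{eq:support}
V_t(x)>\ell_{t,z}(x)\quad\text{whenever }|z|=\rho\text{ and }x\neq z .
\end{equation}
For $x$ within a fixed small distance of $z$, this follows from $\nabla^2v_t>0$. For $x$ outside a fixed large ball, it follows from the uniform quadratic growth of $V_t$. The remaining pairs $(x,z)$ lie in a compact set with $x\neq z$. On this set the strict inequality holds for $V$, which is convex and has positive definite Hessian at $z$. It persists for small $t$, and the claim follows.

Fix such a $t$. By \eqref{eq:support}, $\uV_t=v_t$ on $\{|x|=\rho\}$. Let $|x|>\rho$, take a representation \eqref{eq:rep} for $V_t$, and let $\ell$ be a supporting affine function of $\uV_t$ at $x$. Then $\ell=V_t$ at each $x_i$, and $\ell=\uV_t$ on the convex hull of the $x_i$. Suppose that some $|x_i|\le\rho$. The convex hull then contains a point $z$ with $|z|=\rho$, and $\ell$ touches $V_t$ from below at $z$. Thus $\ell=\ell_{t,z}$, and \eqref{eq:support} forces all the points in \eqref{eq:rep} to equal $z$. This contradicts $|x|>\rho$.

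Consequently, by Lemma \ref{lem:env}, $\uV_t$ is a subsolution in $\{|x|>\rho\}$. Since $\uV_t/v_t\to1$ at infinity, (F3) gives $\uV_t=v_t$ there. By Lemma \ref{lem:EK}, $v_t$ is smooth in $\{|x|>\rho\}$. For small $t$ this set contains $\Phi_t^{-1}(\infty)$, so $g$ is smooth at $\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flower} and the first statement of Theorem \ref{thm:general}]
After an inversion, the domain is $\Sn\setminus K$, and we may assume that $0\in\mathrm{int}\,K$. Choose smooth convex bodies $K_j$ decreasing to $K$, with $K_{j+1}\subset\mathrm{int}\,K_j$. By (F2), the solutions on $\Sn\setminus K_j$ converge to a solution $v^{-2}\mathring g$ of \eqref{eq:f} on $\Sn\setminus K$. By Proposition \ref{prop:convex}, the extension of $v$ by zero is a finite pointwise limit of convex functions. It is therefore convex and continuous, and in particular \eqref{eq:LNb} holds. Smoothness and $\nabla^2v>0$ follow from Lemmas \ref{lem:EK} and \ref{lem:rank} and Proposition \ref{prop:pole}.

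Let $v_1$ and $v_2$ be two solutions which vanish on $\partial K$. For $0<s<1$, the function $sv_1(\cdot/s)$ is a solution on $\Sn\setminus sK$ and is positive on $\partial K$. By (F3) it is at least $v_2$. Letting $s\to1$ gives $v_1\geq v_2$, and uniqueness follows by symmetry.
\end{proof}

\section{The reflection: Theorem \ref{thm:OT} and its consequences}\label{sec:OT}

In Subsection \ref{ssec:pairs} we prove a comparison principle by counting volume. It yields barriers, which allow us in Subsection \ref{ssec:exist} to pass to the limit in a sequence of finite volume problems. In Subsection \ref{ssec:C1} we show that a differentiable solution satisfies the global inequality (i), although its equation is only a local condition. Subsection \ref{ssec:neck} treats thin necks.

\subsection{Transport pairs and a comparison principle}\label{ssec:pairs}

We now write metrics as $g=e^{2w}g_{\Sn}$ and $\hat g=e^{2\hat w}g_{\Sn}$, with volume measures $\vol$ and $\widehat{\vol}$. We measure $d$ in the round metric, and we write $W$ for the endomorphism $-A^u$. With $|x-y|$ the chordal distance, put
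\[
b(x,y)=\ln\frac4{|x-y|^2}.
\]
The quantity $w(x)+\hat w(y)-b(x,y)$ is unchanged if the round metric and the chordal distance are replaced by the Euclidean metric and distance of any stereographic chart. Thus (i) of Theorem \ref{thm:OT} says that this quantity is non-negative.

\begin{defn}
Let $X,Y\subset\Sn$ be disjoint non-empty open sets. Continuous functions $w$ on $X$ and $\hat w$ on $Y$ form a \emph{transport pair} on $(X,Y)$ if the following hold.
\begin{enumerate}[(1)]
\item $w(x)+\hat w(y)\geq b(x,y)$ on $X\times Y$. Points of equality are called \emph{contact pairs}.
\item There is a Borel measure $\gamma$ on $X\times Y$, concentrated on contact pairs, whose marginals are $\vol$ and $\widehat{\vol}$.
\end{enumerate}
If the second marginal is only required to be at most $\widehat{\vol}$, we speak of a \emph{subpair}.
\end{defn}

For $y\in\Sn$ let $h_y=w-b(\cdot,y)$. If $w$ is differentiable at $x$, there is exactly one $y\neq x$ for which $x$ is a critical point of $h_y$. We denote it by $T_w(x)$. In a chart, with $g=e^{2w}\mathring g$, the function $h_y$ is $w+2\ln|\cdot-y|$ up to a constant, and $h_\infty$ is $w$ up to a constant. Hence
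\[
T_w(x)=x+\frac{2\nabla w(x)}{|\nabla w(x)|^2},
\]
with the value $\infty$ when $\nabla w(x)=0$. If $(x,y)$ is a contact pair and $w$ is differentiable at $x$, then $y=T_w(x)$.

By Alexandrov's theorem, a locally semiconvex function has, at almost every point, a second order expansion together with a first order expansion of its gradient. We call such points Alexandrov points.

\begin{lem}\label{lem:local}
Let $w$ be locally semiconvex, let $x$ be an Alexandrov point, and let $y=T_w(x)$.
\begin{enumerate}[(a)]
\item The Hessian of $h_y$ at $x$ is $g(W\cdot,\cdot)$.
\item If $w(x)+\hat w(y)=b(x,y)$, then the singular values of $\ud T_w(x)$ with respect to $g$ and $\hat g$ are $2|\lambda_i(W)|$.
\end{enumerate}
If $\hat w$ is continuous, and $T_w$ is injective on a Borel set $E$ of points as in (b), then
\begin{equation}\label{eq:area}
\widehat{\vol}(T_w(E))=\int_E|\det(2W)|\,\ud\vol .
\end{equation}
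\end{lem}

\begin{proof}
Use a chart in which $x$ and $y$ are finite. Put $p=\nabla w(x)$, so that $|p|=2/|x-y|$, and let $O=I-2|p|^{-2}p\otimes p$. Then
\[
\nabla^2h_y(x)=\nabla^2w+\frac12|p|^2O=e^{2w}W,\qquad \ud T_w(x)=I+\frac2{|p|^2}O\nabla^2w=\frac{2e^{2w}}{|p|^2}OW .
\]
The first identity is (a). In (b) we have $e^{\hat w(y)}=|p|^2e^{-w(x)}$, so $e^{\hat w(y)-w(x)}\ud T_w(x)=2OW$, and $O$ is orthogonal. Finally, $E$ is a countable union of sets on which $T_w$ is Lipschitz, and \eqref{eq:area} is the area formula.
\end{proof}

\begin{lem}\label{lem:comp}
Let $(w_1,\hat w_1)$ be a subpair on $(X_1,Y_1)$ and $(w_2,\hat w_2)$ a transport pair on $(X_2,Y_2)$, where $X_2\subset X_1$ and $Y_1\subset Y_2$. Suppose that, for every $t>0$, the function $e^{nw_1}$ is integrable on $E_t=\{x\in X_2:w_1>w_2+t\}$. Then $w_1\le w_2$ in $X_2$.
\end{lem}

\begin{proof}
Let $F_t=\{y\in Y_1:\hat w_1<\hat w_2-t\}$. If $(x,y)$ is a contact pair of $(w_1,\hat w_1)$ and $x\in E_t$, then
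\[
\hat w_1(y)=b(x,y)-w_1(x)<b(x,y)-w_2(x)-t\le\hat w_2(y)-t,
\]
so $y\in F_t$. In the same way, if $(x,y)$ is a contact pair of $(w_2,\hat w_2)$ and $y\in F_t$, then $x\in E_t$. The conditions on the marginals now give
\[
\int_{E_t}e^{nw_1}\le\int_{F_t}e^{n\hat w_1}\le e^{-nt}\int_{F_t}e^{n\hat w_2}\le e^{-nt}\int_{E_t}e^{nw_2}\le e^{-2nt}\int_{E_t}e^{nw_1}.
\]
Hence the open set $E_t$ has measure zero, and so it is empty.
\end{proof}

For a round ball $B\subset\Sn$, let $e^{2w_B}g_{\Sn}$ be its Poincar\'e metric, and let $\hat B$ be the complementary ball. Then $(w_B,w_{\hat B})$ is a transport pair, and its contact pairs are the pairs of mirror points. In the half-space model, this amounts to the inequality $4|x_ny_n|\le|x-y|^2$ for $x_n>0>y_n$ and the fact that the mirror map is an isometry.

\begin{cor}\label{cor:balls}
Let $(w,\hat w)$ be a transport pair on $(X,Y)$. For all balls $B\subset X$ and $Q\subset Y$,
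\begin{equation}\label{eq:balls}
w\le w_B\text{ in }B,\quad\hat w\geq w_{\hat B}\text{ in }Y,\quad\hat w\le w_Q\text{ in }Q,\quad w\geq w_{\hat Q}\text{ in }X .
\end{equation}
If $(X,Y)=(\Omega,\hat\Omega)$ and $\partial\Omega$ is smooth, then $w+\ln d$ and $\hat w+\ln d$ tend to zero at $\partial\Omega$.
\end{cor}

\begin{proof}
For $B\Subset X$, the first inequality follows from Lemma \ref{lem:comp}. The general case follows by exhausting $B$. The second inequality is obtained by applying (1) to $y$ and its mirror point in $B$. The other two follow by symmetry. For the last statement, use interior and exterior balls of a fixed radius which are tangent to $\partial\Omega$.
\end{proof}

\subsection{Existence and uniqueness}\label{ssec:exist}

\begin{proof}[Proof of Theorem \ref{thm:OT}]
A pair satisfying (i) and (ii) is a transport pair on $(\Omega,\hat\Omega)$. By Corollary \ref{cor:balls}, the difference of two such pairs tends to zero at $\partial\Omega$. The sets $E_t$ in Lemma \ref{lem:comp} are then relatively compact. So there is at most one transport pair on $(\Omega,\hat\Omega)$, and it has the stated boundary behavior. We construct it in three steps.

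\medskip
\noindent\underline{Step 1:} Let $X\Subset\Omega$ and $Y\Subset\hat\Omega$ be non-empty open sets. We construct a transport pair on $(X,Y)$ by minimizing
\[
J(w,\hat w)=\int_Xe^{nw}+\int_Ye^{n\hat w}
\]
over all $w\in C^0(\bar X)$ and $\hat w\in C^0(\bar Y)$ with $w(x)+\hat w(y)\geq b(x,y)$.

Replacing $w$ by $\max_{y}(b(\cdot,y)-\hat w(y))$, and then $\hat w$ by $\max_x(b(x,\cdot)-w(x))$, preserves the constraint and does not increase $J$. Since $b$ is Lipschitz on $\bar X\times\bar Y$, there is a uniformly Lipschitz minimizing sequence. It is bounded above because $J$ is bounded, and bounded below because of the constraint. Hence a minimizer exists, and by minimality
\begin{equation}\label{eq:conj}
w(x)=\max_{y\in\bar Y}\big(b(x,y)-\hat w(y)\big),\qquad\hat w(y)=\max_{x\in\bar X}\big(b(x,y)-w(x)\big).
\end{equation}

We compute the first variation as in Gangbo \cite{Ga}. For $\varphi\in C^0(\bar Y)$, put
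\[
w_\varepsilon(x)=\max_{y\in\bar Y}\big(b(x,y)-\hat w(y)-\varepsilon\varphi(y)\big).
\]
Then $|w_\varepsilon-w|\le|\varepsilon|\max|\varphi|$. Where $w$ is differentiable, the first maximum in \eqref{eq:conj} is attained only at $T_w(x)$, and so $(w_\varepsilon-w)/\varepsilon\to-\varphi\circ T_w$. Differentiating $J(w_\varepsilon,\hat w+\varepsilon\varphi)$ at $\varepsilon=0$ gives
\[
\int_X(\varphi\circ T_w)\,e^{nw}=\int_Y\varphi\,e^{n\hat w}.
\]
Thus $T_w$ pushes $\vol$ forward to $\widehat{\vol}$, and $(w,\hat w)$ is a transport pair.

\medskip
\noindent\underline{Step 2:} Let $X_j$ and $Y_j$ exhaust $\Omega$ and $\hat\Omega$, and let $(w_j,\hat w_j)$ be the pairs from Step 1, with measures $\gamma_j$. By \eqref{eq:balls} these functions are locally uniformly bounded. By \eqref{eq:conj} they are locally uniformly Lipschitz and semiconvex. Along a subsequence, they converge locally uniformly to locally semiconvex functions $w$ and $\hat w$ satisfying (1). We may also assume that $\gamma_j$ converges vaguely on $\Omega\times\hat\Omega$ to a measure $\gamma$, which is concentrated on contact pairs.

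We must check that no mass is lost at the boundary. Let $K\subset\Omega$ be compact, and let $(x,y)$ be a contact pair of $(w_j,\hat w_j)$ with $x\in K$. Then
\[
\hat w_j(y)=b(x,y)-w_j(x)\le C_K .
\]
Suppose that $d(y)\le\varepsilon$. Take an interior ball of fixed radius $r_0$, tangent to $\partial\Omega$ at the point nearest to $y$, and let $B$ be the concentric ball of radius $r_0-\varepsilon$. For $j$ large, depending only on $\varepsilon$, we have $B\subset X_j$. Then \eqref{eq:balls} gives
\[
\hat w_j(y)\geq w_{\hat B}(y)\geq-\ln\varepsilon-C .
\]
For small $\varepsilon$ the two bounds are incompatible. Hence, for large $j$, the restriction of $\gamma_j$ to $K\times\hat\Omega$ is supported in a fixed compact set. It follows that the first marginal of $\gamma$ is $\vol$. By symmetry the second is $\widehat{\vol}$. Since $w$ is differentiable almost everywhere, $\gamma$ is concentrated on the graph of $T=T_w$. This proves (i) and (ii).

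\medskip
\noindent\underline{Step 3:} We verify the equation and the minimizing property. Let $G$ be the set of Alexandrov points $x$ such that $(x,T(x))$ is a contact pair and $\hat w$ is differentiable at $T(x)$. By (ii), $G$ has full measure. On $G$ we have $T_{\hat w}(T(x))=x$, so $T$ is injective there. For every Borel set $E\subset G$, (ii) and \eqref{eq:area} give
\[
\vol(E)=\widehat{\vol}(T(E))=\int_E|\det(2W)|\,\ud\vol .
\]
Each $x\in G$ minimizes $h_{T(x)}$, so $W\geq0$ on $G$ by Lemma \ref{lem:local}(a). Therefore $W>0$ and $\det W=2^{-n}$ almost everywhere. The same argument applies to $\hat w$.

Finally, let $\varphi$ and $\hat\varphi$ be continuous and compactly supported, and suppose that $(w+\varphi,\hat w+\hat\varphi)$ satisfies (1). Then $\varphi(x)+\hat\varphi(y)\geq0$ on contact pairs of $(w,\hat w)$. The change in total volume is
\[
\int(e^{n\varphi}-1)\,\ud\vol+\int(e^{n\hat\varphi}-1)\,\ud\widehat{\vol}\geq n\int\big(\varphi(x)+\hat\varphi(y)\big)\,\ud\gamma\geq0 .\qedhere
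\]
\end{proof}

The following corollary proves Remark \ref{rem:Lav}.

\begin{cor}\label{cor:sub}
Let $1\le k\le n$. On each component of $\Omega$ and of $\hat\Omega$, the transport solution is no larger than the metric given by the viscosity solution of \eqref{eq:LNa}--\eqref{eq:LNb}.
\end{cor}

\begin{proof}
By Maclaurin's inequality, the transport solution satisfies $W\in U$ almost everywhere, where $U$ is the set associated with $\sigma_k$. Since $w$ is locally semiconvex, Jensen's lemma \cite[Lemma A.3]{CIL} shows that it is a viscosity subsolution. Now apply (F1) and (F3).
\end{proof}

\subsection{Differentiable solutions and proof of Theorem \ref{thm:dual}}\label{ssec:C1}

\begin{prop}\label{prop:global}
Let $\Omega$ be a bounded domain with smooth boundary, and let $w\in C^1(\Omega)$ be such that $w+\ln d$ is bounded. Suppose that $W\geq0$ in the viscosity sense, so that $w$ is locally semiconvex. Suppose also that $W>0$ at every Alexandrov point. Then:
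\begin{enumerate}[(a)]
\item $T_w$ maps $\Omega$ continuously onto $\hat\Omega$;
\item every $x\in\Omega$ minimizes $h_{T_w(x)}$ over $\Omega$;
\item $T_w$ is injective on the set of Alexandrov points.
\end{enumerate}
\end{prop}

\begin{proof}
\noindent\underline{Step 1:} On each compact subset of $\Omega$, we approximate $w$ uniformly by smooth functions with $W>0$. The perturbation we use is of the kind in \cite{LNW}.

In the Euclidean chart, the hypothesis reads $\nabla^2v\le\beta I$, where $\beta=|\nabla v|^2/(2v)$ is continuous. Let $\psi=1+|x|^2$, and for small $\varepsilon>0$ put $\tilde v=v-\varepsilon\psi$ and $\tilde\beta=|\nabla\tilde v|^2/(2\tilde v)$. The function $(z,p)\mapsto|p|^2/(2z)$ is convex for $z>0$, so
\[
\tilde\beta\geq\beta-\varepsilon\Big(\frac{\nabla v\cdot\nabla\psi}v-\frac{|\nabla v|^2\psi}{2v^2}\Big)\geq\beta-\varepsilon\frac{|\nabla\psi|^2}{2\psi}=\beta-2\varepsilon+\frac{2\varepsilon}\psi .
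\]
Hence $\nabla^2\tilde v\le(\beta-2\varepsilon)I\le(\tilde\beta-2\varepsilon/\psi)I$. Because $\tilde v$ is $C^1$, its mollifications converge to it in $C^1$, and sufficiently fine mollifications satisfy $W>0$.

\medskip
\noindent\underline{Step 2:} Let $y\in\hat\Omega$ and $h=h_y$. Then $h\to\infty$ at $\partial\Omega$. We claim that a strict local minimum point $x_1$ of $h$ is its only global minimum point.

Suppose instead that $h(x_2)\le h(x_1)$ for some $x_2\neq x_1$. Join $x_1$ to $x_2$ by a path in $\Omega$. Choose a closed ball $\bar B\subset\Omega\setminus\{x_2\}$ about $x_1$ and $\delta\in(0,1)$ such that $h>h(x_1)+2\delta$ on $\partial B$. Let $M$ be the maximum of $h$ on the union of $\bar B$ and the path.

By Step 1 and Lemma \ref{lem:local}(a), there is a smooth function $\tilde h$ near the compact set $\{h\le M+3\}$, with $|\tilde h-h|<\delta$, whose critical points are all non-degenerate local minima. Let $Z$ be the component of $\{h\le M+3\}\cap\{\tilde h\le M+1\}$ which contains $\bar B$ and the path. It is a compact subset of $\{h<M+3\}$, and it is preserved by the negative gradient flow of $\tilde h$. Every trajectory in $Z$ converges to a local minimum, and the basin of each local minimum is open. As $Z$ is connected, it contains only one critical point.

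On the other hand, $\tilde h>h(x_1)+\delta$ on $\partial B$, while $\tilde h<h(x_1)+\delta$ at $x_1$ and at $x_2$. The minima of $\tilde h$ over $\bar B$ and over $Z\setminus B$ are therefore attained at two different critical points in $Z$. This contradiction proves the claim.

\medskip
\noindent\underline{Step 3:} The map $T_w:\Omega\to\Sn$ is continuous, so $G=T_w^{-1}(\hat\Omega)$ is open. For every $y\in\hat\Omega$, the function $h_y$ has a minimum point. Thus $G$ is non-empty and $T_w(G)=\hat\Omega$.

By Lemma \ref{lem:local}(a) and Step 2, each Alexandrov point $x\in G$ is the only minimum point of $h_{T_w(x)}$. By density and continuity, every $x\in\bar G\cap\Omega$ minimizes $h_{T_w(x)}$. For such an $x$, the point $y=T_w(x)$ cannot lie on $\partial\Omega$. Otherwise, along the inner normal at $y$, we would have
\[
h_y=-\ln d+2\ln d+O(1)\to-\infty .
\]
Hence $G$ is relatively closed, so $G=\Omega$. This proves (a), (b) and (c).
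\end{proof}

Under the assumptions of Proposition \ref{prop:global}, define
\begin{equation}\label{eq:dual}
\hat w(y)=\max_{x\in\Omega}\big(b(x,y)-w(x)\big),\qquad y\in\hat\Omega .
\end{equation}
This function is locally Lipschitz, condition (1) holds, and $(x,T_w(x))$ is a contact pair for every $x\in\Omega$.

\begin{cor}\label{cor:dual}
If in addition $w$ is smooth, then $T_w:\Omega\to\hat\Omega$ is a diffeomorphism, $\hat w$ is smooth, and $\hat w\to\infty$ at $\partial\Omega$. If $\lambda_1,\dots,\lambda_n$ are the eigenvalues of $W$ at $x$, then the corresponding eigenvalues for $\hat g$ at $T_w(x)$ are $1/(4\lambda_1),\dots,1/(4\lambda_n)$.
\end{cor}

\begin{proof}
The map $T_w$ is bijective by Proposition \ref{prop:global}, and it is a local diffeomorphism by Lemma \ref{lem:local}(b). Hence $\hat w(y)=b(T_w^{-1}(y),y)-w(T_w^{-1}(y))$ is smooth. The point $T_w(x)$ minimizes $\hat w-b(x,\cdot)$. Thus $T_{\hat w}=T_w^{-1}$, and the eigenvalues $\hat\lambda_i$ for $\hat g$ are non-negative. By Lemma \ref{lem:local}(b), the numbers $2\lambda_i$ and $2\hat\lambda_i$ are the singular values of mutually inverse linear maps, which gives the formula.

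For $y$ near $\partial\Omega$, test \eqref{eq:dual} with the point $x\in\Omega$ on the same normal geodesic with $d(x)=d(y)$. This gives $\hat w(y)\geq-\ln d(y)-C$.
\end{proof}

In view of (F1), Corollary \ref{cor:dual} proves the second statement of Theorem \ref{thm:general}.

\begin{proof}[Proof of Theorem \ref{thm:dual}]
Let $w$ correspond to the viscosity solution, and suppose that it is $C^1$. At Alexandrov points we have $W>0$ and $\det(2W)=1$. By (F1), Proposition \ref{prop:global} applies. Define $\hat w$ by \eqref{eq:dual}, and let $G$ be the set of Alexandrov points. For each Borel set $F\subset\hat\Omega$, formula \eqref{eq:area} gives
\[
\vol(T_w^{-1}(F))=\vol(G\cap T_w^{-1}(F))=\widehat{\vol}(T_w(G)\cap F)\le\widehat{\vol}(F).
\]
So $(w,\hat w)$ is a subpair on $(\Omega,\hat\Omega)$. Since $w$ and the transport solution have the same boundary behavior, Lemma \ref{lem:comp} shows that $w$ is at most the transport solution. Corollary \ref{cor:sub} gives the opposite inequality. This proves the first assertion.

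Assume (a). The solution is smooth by Lemma \ref{lem:EK}. By Corollary \ref{cor:dual}, $T$ is a diffeomorphism onto $\hat\Omega$, and $\hat w$ is a smooth solution there, because $\prod(4\lambda_i)^{-1}=2^{-n}$. This gives (b), (c) and the final assertion. After an inversion, the same argument shows that (b) implies (a).

Assume (c), and let $w$ now be the transport solution. Since $\nabla w(x)=\nabla_xb(x,T(x))$ almost everywhere, $w$ is locally $C^{1,1}$. By Theorem \ref{thm:OT} and Lemma \ref{lem:EK}, it is a smooth solution of \eqref{eq:LNa}--\eqref{eq:LNb}. This gives (a).
\end{proof}

\subsection{Thin necks and proof of Theorem \ref{thm:neck}}\label{ssec:neck}

The viscosity solution on a disconnected set is determined on each component separately, while the transport solution depends on all the components at once. We show that $C^1$ solutions on thinner and thinner necks would force the two to agree.

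\begin{proof}[Proof of Theorem \ref{thm:neck}]
Suppose that there are smooth domains $\Omega_j\supset D$, contained in the $1/j$-neighborhood of $D\cup N$, whose viscosity solutions $w_j$ are $C^1$. By Theorem \ref{thm:dual}, these belong to transport pairs $(w_j,\hat w_j)$ on $(\Omega_j,\hat\Omega_j)$, with measures $\gamma_j$. Put $Y=\hat D\setminus N$. We have $\hat\Omega_j\subset\hat D$, and each compact subset of $Y$ lies in $\hat\Omega_j$ for large $j$.

Applying \eqref{eq:balls} with fixed balls $B\subset D$ and $Q\Subset Y$ gives
\begin{equation}\label{eq:lower}
w_j\geq-C\text{ in }\Omega_j,\qquad\hat w_j\geq-C\text{ in }\hat\Omega_j .
\end{equation}
The same inequalities give locally uniform upper bounds in $D$ and in $Y$. Every point of $\Omega_j$ or $\hat\Omega_j$ belongs to a contact pair, so
\[
w_j=\max_y\big(b(\cdot,y)-\hat w_j(y)\big),\qquad\hat w_j=\max_x\big(b(x,\cdot)-w_j(x)\big).
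\]
These functions are therefore locally uniformly Lipschitz in $D$ and in $Y$ respectively. Along a subsequence, $w_j\to w$ in $D$ and $\hat w_j\to\hat w$ in $Y$ locally uniformly, and $\gamma_j\to\gamma$ vaguely on $D\times Y$.

We check again that no mass is lost. Let $K\subset D$ and $L\subset Y$ be compact, and write $|\cdot|$ for spherical measure. By \eqref{eq:lower}, a contact pair $(x,y)$ with $x\in K$ has $\hat w_j(y)=b(x,y)-w_j(x)\le C_K$. Hence
\[
\gamma_j\big(K\times(\hat\Omega_j\setminus L)\big)\le e^{nC_K}|\hat D\setminus L| .
\]
In the same way,
\[
\limsup_{j\to\infty}\gamma_j\big((\Omega_j\setminus K)\times L\big)\le e^{nC_L}\limsup_{j\to\infty}|\Omega_j\setminus K|=e^{nC_L}|D\setminus K| .
\]
Since $N$ has measure zero, the first bound tends to zero as $L$ exhausts $Y$. The second tends to zero as $K$ exhausts $D$. Thus $(w,\hat w)$ is a transport pair on $(D,Y)$.

By \eqref{eq:lower}, the function $\sup_{x\in D}(b(x,\cdot)-w(x))$ is finite and continuous on $\hat D$. It equals $\hat w$ almost everywhere, because almost every $y$ belongs to a contact pair. Replacing $\hat w$ by this function, we obtain a transport pair on $(D,\hat D)$. So $w$ is the transport solution of $D$. In particular, $w+\ln d\to0$ at $\partial D$, and
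\begin{equation}\label{eq:avoid}
T_w(x)\in\hat D\quad\text{for almost every }x\in D .
\end{equation}

Let $D_1$ be a component of $D$, and let $w_1$ be the transport solution of $D_1$ alone. Lemma \ref{lem:comp} gives $w\le w_1$ in $D_1$. As a locally uniform limit of viscosity solutions, $w$ is a viscosity solution. It blows up at $\partial D_1$, so it is the solution of \eqref{eq:LNa}--\eqref{eq:LNb} on $D_1$. Corollary \ref{cor:sub} then gives $w_1\le w$.

Therefore $w=w_1$ in $D_1$, and $T_w$ pushes the volume of $D_1$ forward to a measure with positive density on $\hat D_1$. The set $\hat D_1$ contains the non-empty open set $D\setminus D_1$. This contradicts \eqref{eq:avoid}.
\end{proof}

\end{document}
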